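\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\newcommand{\BA}{\mathbb{A}}\newcommand{\BC}{\mathbb{C}}\newcommand{\BL}{\mathbb{L}}
\newcommand{\BP}{\mathbb{P}}\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BR}{\mathbb{R}}
\newcommand{\BV}{\mathbb{V}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\cD}{\mathcal{D}}\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}\newcommand{\CM}{\mathcal{M}}\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CP}{\mathcal{P}}\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}\newcommand{\CU}{\mathcal{U}}\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}\newcommand{\CY}{\mathcal{Y}}\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\sX}{\mathscr{X}}\newcommand{\fkg}{\mathfrak{g}}\newcommand{\fkq}{\mathfrak{q}}
\newcommand{\sh}{\mathsf{h}}\newcommand{\sz}{\mathsf{z}}
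\newcommand{\GL}{\mathrm{GL}}\newcommand{\U}{\mathrm{U}}\newcommand{\corr}{\mathrm{corr}}
\newcommand{\ov}{\overline}\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

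\title{Arithmetic diagonal cycles without regular support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We relate the arithmetic intersection numbers of diagonal cycles on compact unitary Shimura varieties to the derivative of the Jacquet--Rallis relative trace formula, in every dimension and with no regularity assumption on the test function. Self-intersections and all singular terms are included. The identity is semi-global: it holds at every odd prime unramified in the CM field, modulo the logarithms of the other primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gross and Zagier \cite{GZ} compute the height pairing of a Heegner point with its Hecke translates, including those translates which contain the point itself. In higher dimension, the place of the Heegner point is taken by the arithmetic diagonal cycle $z$ of Gan, Gross and Prasad \cite{GGP}, on a Shimura variety for $\U(n-1)\times\U(n)$. W.~Zhang \cite{Z12} proposed to compare its heights with the derivative of the relative trace formula of Jacquet and Rallis. Rapoport, Smithling and Zhang \cite{RSZ} constructed integral models on which this proposal becomes a precise conjecture, of the shape
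\[
 \Int(f)=-\partial J(f')-(\text{a correction term}).
\]
Their main theorem \cite[Th.~1.2]{RSZ} establishes, for $n\le 3$, the part of this identity which belongs to a non-split finite place. The arithmetic fundamental lemma \cite{Z21,MZ,ZZ} and the arithmetic transfer theorem of Z.~Zhang \cite{ZZ} have since removed the bound on $n$ at the inert places. At the archimedean places, Qiu \cite{Q} has recently obtained a comparison for the complex two-ball, modulo orbital integrals on the unitary group.

These results concern regular semisimple orbits. To deduce a global statement from them, one assumes that $f$ has \emph{regular support} at some place. The cycles $z$ and $R(f)z$ are then disjoint in the generic fiber, and no singular orbit occurs in the trace formula. This assumption excludes the self-intersection of $z$, and it is not available in the setting of the global conjecture with trivial level structure \cite[Conj.~8.2]{RSZ}. The purpose of the present paper is to remove it.

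We now describe the result. Let $F/F_0$ be a CM extension with $F_0\ne\BQ$, and let $n\geq 2$. Let $W=Fe\oplus W^\flat$ be a hermitian space of signature $(n-1,1)$ at one real place and $(n,0)$ at the others, with $\xi_0:=(e,e)$ totally positive. (Our forms are the negatives of those in \cite{RSZ}.) Let $p$ be an odd prime which is unramified in $F$. For each $v\mid p$ we take as level structure the stabilizers of a self-dual lattice $\Lambda^\flat_v\subset W^\flat_v$ and of $O_{F,v}e\oplus\Lambda_v^\flat$, where
\begin{equation}\label{xi0}
 \ord_v\xi_0=0,\quad\text{or $v$ is inert and }\ord_v\xi_0=1 .
\end{equation}
These are the hyperspecial type and the AT type (1) of \cite[\S4]{RSZ}. The level away from $p$ is arbitrary. We equip $z$ with a Green current which is the Poincar\'e series of a fixed invariant current $\fkg_0$ on the symmetric domain, cf.~Section \ref{s:main}. The integral model lives over $O_E\otimes\BZ_{(p)}$, where $E$ is the reflex field. Hence the normalized Gillet--Soul\'e pairing $\Int(f)$ of $\wh z$ with its Hecke translate is well-defined modulo
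\[
 \BL=\BL_p:=\sum_{\ell\neq p}\ov\BQ\log\ell\subset\BC .
\]
Note that $\log p\notin\BL$, by Baker's theorem.

For $v\mid\infty$, let $W^{(v)}=Fe\oplus W^{\flat(v)}$ be the nearby space which is indefinite at $v$. For a Schwartz function $\psi$ on $\U(n-1,1)$ we have the unitary relative trace formula
\[
 J^{(v)}(\psi\otimes f):=\int_{[\U(W^{\flat(v)})]}\ \sum_{g\in\U(W^{(v)})(F_0)}(\psi\otimes\wt f)(h^{-1}gh)\,dh,
 \qquad \wt f(g):=\int f(h,gh)\,dh .
\]
Let $J(f',s)$ be Zydor's distribution on $G'=\mathrm{Res}_{F/F_0}(\GL_{n-1}\times\GL_n)$, and let $\partial J(f')$ be its derivative at $s=0$, as in \cite[\S7.2]{RSZ}.

\begin{theorem}\label{main}
There exist a Gaussian test function $f'_\infty\in C_c^\infty(G'(F_0\otimes\BR))$ and Schwartz functions $f_{\corr,v}$ on $\U(n-1,1)$, for $v\mid\infty$, with the following property. Let $f$ be any $\ov\BQ$-valued element of the prime-to-$p$ Hecke algebra, and let $f'$ be a $\ov\BQ$-valued transfer of $f$ which is standard at $p$. Then
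\[
 \Int(f)\equiv-\partial J(f'_\infty\otimes f')-\sum_{v\mid\infty}J^{(v)}(f_{\corr,v}\otimes f)\pmod{\BL}.
\]
The functions $f'_\infty$ and $f_{\corr,v}$ are independent of $f$, of $p$, and of the level.
\end{theorem}

The precise conditions on $f'$ are given in Section \ref{s:main}. For the unit element $f$, the theorem computes the self-intersection number of $\wh z$. The proof gives more: both sides are sums over the rational points of a categorical quotient, and the identity holds for each point separately, however singular (Theorem \ref{terms}).

Since the logarithms of the primes are linearly independent over $\ov\BQ$, we may let $p$ vary.

\begin{corollary}
In the setting of \cite[Conj.~8.2]{RSZ}, assume that $F_0\neq\BQ$, and use the Green current above. Let $S$ consist of $2$, the primes ramified in $F$, and the primes at which $f$ or $f'$ is not standard. Then the identity of Theorem \ref{main} holds modulo $\sum_{\ell\in S}\ov\BQ\log\ell$.\qed
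\end{corollary}

This falls short of the full conjecture in three respects. We do not determine the coefficients of $\log\ell$ for $\ell\in S$; in particular, the ramified places in \cite[Th.~1.2]{RSZ} are not covered. We do not treat $F_0=\BQ$. Finally, as in \cite{Q}, our correction term lives on the unitary side; writing it as $J(f'_\corr)$ requires an archimedean transfer of $f_{\corr,v}$, which we do not construct.

Let us indicate the method and its sources. No singular term is ever evaluated. We define the geometric terms by deformation to the normal cone, a technique developed in Arakelov theory by Hu \cite{Hu}. We then run W.~Zhang's induction \cite{Z21}, which is based on the modularity of special divisors, directly on these global terms. We use a variant of the relative Cayley map of \cite{Z21,ZZ}, and the passage to cycles of degree zero from \cite{MZ,ZZ}. At each step one constant is left undetermined. We show that it vanishes by comparing modular forms of different weights, an idea taken from the work of Yuan and S.~Zhang \cite{YZ}. An induction on the dimension is also used for arithmetic volumes by Bruinier and Howard \cite{BH}. At infinity we need an exact identity between the test function of Mihatsch, Sankaran and Yang \cite{MSY} and a Green form of the type studied by Garcia and Sankaran \cite{GaS}. We deduce it from a heat equation, in the manner of Vign\'eras \cite{V}. The singular transfer of Chaudouard and Zydor \cite{CZ} then carries archimedean information from the regular orbits to all orbits.

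The paper is organized as follows. Section \ref{s:gp} contains the linear algebra and the distributions. Section \ref{s:arch} treats the archimedean places. In Sections \ref{s:loc} and \ref{s:cyc} we define the geometric terms. In Section \ref{s:comp} we compare them with the analytic terms, and in Section \ref{s:main} we deduce Theorem \ref{main}.

\subsection*{Notation}
We write $\BA$ for the adeles of $F_0$, and $[H]=H(F_0)\bs H(\BA)$. Let $\eta$ be the quadratic character of $F/F_0$. We extend it to a Hecke character $\wt\eta$ of $F$ which is $x/|x|$ at each infinite place and is unramified outside $2\,\mathrm{disc}(F)$. Its values on finite ideles are algebraic. For a matrix $h$ we abbreviate $\eta(\det h)$ and $|\det h|$ to $\eta(h)$ and $|h|$. Haar measures at finite places give rational volume to compact open subgroups, and volume $1$ to hyperspecial ones. Compact real unitary groups have volume $1$. Adelic measures are product measures.

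\section{Group-theoretic setup}\label{s:gp}

\subsection{Three models}
Let $V$ be a hermitian space of dimension $m\geq1$. Let $V'$ be the space of pairs $(b,c)$ of a column and a row of length $m$ over $F_0$. Put $q(u)=(u,u)$ and $q(b,c)=cb$, and write $u^*=(\,\cdot\,,u)$. Let $S_m=\{\gamma\in\mathrm{Res}_{F/F_0}\GL_m\mid\gamma\ov\gamma=1\}$. The \emph{models of rank $m$} are the following pairs of a $\GL_m$-variety $Y'$ and a $\U(V)$-variety $Y_V$:
\[
\begin{array}{lll}
\text{Lie:}&Y'=\mathfrak{gl}_m\times V',&Y_V=\Herm(V)\times V;\\
\text{semi-Lie:}&Y'=S_m\times V',&Y_V=\U(V)\times V;\\
\text{group:}&Y'=S_{m+1},&Y_V=\U(Fe\oplus V).
\end{array}
\]
In the last line, $\xi_0=(e,e)$ is totally positive and satisfies \eqref{xi0}. In each model $Y'$ and $Y_V$ have the same categorical quotient $\CA$. It records the characteristic polynomial $\chi$ of the matrix, together with the numbers $c\gamma^ib$, resp.\ $(g^iu,u)$; in the group model one takes the upper left entries of the powers of the matrix. In the first two models, $\xi(a)$ denotes the value of $q$ at $a\in\CA$.

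A point of $\CA(\BR)$ is \emph{positive} if it comes from the positive definite space. A point of $\CA(F_0)$ is positive if it is so at all real places. The positive locus is closed. It is compact in the group model, and compact for fixed $(\chi,\xi)$ in the other two. A positive point with $\xi=0$ comes from $u=0$. A regular semisimple $a\in\CA(\BR)$ comes from a unique $V$, whose signature we call the signature of $a$.

For $y\in Y'$ put $\Delta(y)=\det(b,\gamma b,\dots,\gamma^{m-1}b)$, resp.\ $\det(e,\gamma e,\dots,\gamma^me)$ in the group model. Let $\Delta^-(y)$ be the same expression for the transpose of $y$. The transfer factor is $\Omega_v(y)=\wt\eta_v(\det(\gamma)^{-\lfloor k/2\rfloor}\Delta(y))$, where $k$ is the size of $\gamma$; in the Lie model it is $\eta_v(\Delta(y))$. For $y$ regular semisimple with image $a$, put
\[
 \Orb(a,\Phi',s)=\Omega_v(y)\,\Bigl|\frac{\Delta^-(y)}{\Delta(y)}\Bigr|^{s}\int_{\GL_m(F_{0,v})}\Phi'(h^{-1}y)\,\eta(h)|h|^{2s}\,dh .
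\]
The exponent $2s$ corresponds to $|\det|_F^s$ in \cite{RSZ}. As usual, $\Phi'$ is a \emph{transfer} of a family $(\Phi_V)_V$ if $\Orb(a,\Phi',0)$ is the orbital integral of $\Phi_V$ whenever $a$ comes from $V$.

Transfers exist in both directions at finite places \cite{Z14}. Orbital integrals are there finite sums with algebraic coefficients. By applying a $\ov\BQ$-linear retraction $\BC\to\ov\BQ$, we see that $\ov\BQ$-valued functions have $\ov\BQ$-valued transfers.

Let $v\mid p$, and let $\Lambda_v\subset V_v$ be self-dual. The \emph{standard functions} in the semi-Lie model are the characteristic functions of the integral points. In the group model they are the characteristic function of the stabilizer of $O_{F,v}e\oplus\Lambda_v$, and $\eta_v(\xi_0)^m$ times the characteristic function of the integral points of $S_{m+1}$ whose lower left block is divisible by $\xi_0$. By the fundamental lemma \cite{Y,BP,ZZ}, the standard function on $Y'$ is a transfer of the standard function on $Y_V$ and of $0$ for the other hermitian space.

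\subsection{Charts}
By a \emph{chart} we mean a pair of equivariant $F_0$-isomorphisms between two models, defined over Zariski open subsets of the quotients and inducing the same map on them. We allow a model to be multiplied by a line with trivial action. The charts below multiply $\Delta$ and $\Delta^-$ by invertible functions on $\CA$. Hence they change $\Omega_v$ by a factor $\wt\eta_v(r(a))$. We absorb this factor into $\Phi'_v$; its product over all $v$ is $1$ at rational points.

Fix $\vartheta\in F^\times$ with $\ov\vartheta=-\vartheta$, and let $\zeta\in F$ have norm one. The \emph{Cayley chart} $X\mapsto\zeta(X-\vartheta)(X+\vartheta)^{-1}$ identifies the locus $\chi(\zeta)\neq0$ of the semi-Lie model with an open part of the Lie model. It identifies the same locus in the group model with an open part of the Lie model times a line, by means of the coordinates
\begin{equation}\label{blocks}
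 X=\begin{pmatrix}d&c\\ \xi_0b&X^\flat\end{pmatrix},\qquad x=\begin{pmatrix}d&u^*\\ \xi_0u&x^\flat\end{pmatrix}.
\end{equation}
Cayley charts need not respect integrality at $p$. For this we use the following.

\begin{lemma}\label{cayley}
Let $a\in\CA(F_0)$ be a $p$-integral point of the group model. There is a chart from a neighborhood of $a$ to the semi-Lie model of the same rank times a line, with the following properties on the fibers over $a$.
\begin{enumerate}
\item There are $\mu,\mu'\in O_{F,(p)}$, with $\mu'$ of norm one, such that the chart sends $\left(\begin{smallmatrix}d&c\\ b&g_1\end{smallmatrix}\right)\in Y_V$ to $(g^\flat,u)$, where
\[
 g^\flat=g_1+\mu bc,\qquad u=b/\xi_0,\qquad u^*g^\flat=\mu'c,\qquad q(u)=(1-d\ov d)/\xi_0 .
\]
\item The standard functions at $p$ correspond to each other.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_0$ be the value of $d$ at $a$. We choose $\zeta\ne d_0$ of norm one such that $(\zeta-d_0)^{-1}$ is $p$-integral. By weak approximation this is a local problem. At an inert place take $\zeta\not\equiv d_0$. At a split place, where $d_0=(d_1,d_2)$, take $\zeta=(p,p^{-1})$ if $d_1$ is a unit, $(p^{-1},p)$ if only $d_2$ is a unit, and $1$ otherwise. Put
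\[
 \mu(d)=(\zeta-d)^{-1},\qquad \mu'(d)=\mu(d)(1-d\ov d)-\ov d=\zeta\mu(d)/\ov{\mu(d)},
\]
and let $\mu,\mu'$ be the values at $d_0$. For a block matrix $g$ or $\gamma$, define $g^\flat$ or $\gamma^\flat$ by adding $\mu(d)bc$ to the lower right block. Multiplying out, we find that $g$ is unitary if and only if
\[
 g^\flat\in\U(V),\qquad b^*b=\xi_0(1-d\ov d),\qquad b^*g^\flat=\xi_0\mu'(d)c,
\]
and that $\gamma\in S_{m+1}$ if and only if
\[
 \gamma^\flat\in S_m,\qquad \ov cb=1-d\ov d,\qquad \gamma^\flat\ov b=\mu'(d)b,\qquad \ov c\gamma^\flat=\mu'(d)c .
\]
Put $b'=\mu(d)b/(\mu\xi_0)$. We send $g$ to $(g^\flat,b')$, and take the imaginary part of $\zeta\mu(d)$ as the coordinate on the line. This map is invertible near $a$, because $\xi_0\mu\ov\mu\,q(b')=\zeta\mu(d)+\ov{\zeta\mu(d)}-1$ recovers the real part.

On the linear side put also $c'=\ov{\mu(d)c/\mu}$. Then $\gamma^\flat\ov{b'}=\mu'b'$ and $c'\gamma^\flat=\mu'\ov{c'}$. Let $\chi^\flat$ be the characteristic polynomial of $\gamma^\flat$ on the fiber. The semi-local ring $O_{F,(p)}[T]/(\chi^\flat)$, with the involution $\ov T=T^{-1}$, is \'etale over its fixed ring. By Hilbert's Theorem 90 it contains a unit $B$ with $T\ov B=\mu'B$. After symmetrizing, we may represent $B$ by a Laurent polynomial which satisfies the same equation. We send $\gamma$ to $(\gamma^\flat,B(\gamma^\flat)^{-1}b',c'B(\gamma^\flat))$, which lies in $S_m\times V'$.

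The two maps are given by the same formulas on invariants. On the fiber, they and their inverses are $p$-integral in the coordinates $g_1,c,b/\xi_0$. Moreover $\Delta$ changes by $\xi_0^m\det B(\gamma^\flat)$. This gives (2).
\end{proof}

\subsection{The global distributions}
For a Schwartz function $\Phi'$ on $\mathfrak{gl}_{m+1}(\BA)$, and hence for the Lie model, Zydor \cite{Zy1} regularizes the integral
\begin{equation}\label{naive}
 \int_{[\GL_m]}\Bigl(\sum_{y\in Y'_a(F_0)}\Phi'(h^{-1}y)\Bigr)\eta(h)|h|^{2s}\,dh,\qquad a\in\CA(F_0).
\end{equation}
He subtracts truncated parabolic kernels and takes the constant term in the truncation parameter. The result $J_a(\Phi',s)$ is holomorphic near $s=0$. It transforms under $\GL_m(\BA)$ as \eqref{naive} formally does, and it depends only on the restriction of $\Phi'$ to $Y'_a(\BA)$. The truncated integrals converge absolutely, even after summation over $a$. By Banach--Steinhaus, any sum of the $J_a$ is therefore continuous in $\Phi'$, locally uniformly in $s$. For $a$ regular semisimple, $J_a$ is the product of the local orbital integrals.

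The next lemma, modeled on the regularization in \cite{KR}, lets us dispense with truncation.

\begin{lemma}\label{center}
There is an element $\sz$ of the center of the enveloping algebra of $\mathfrak{gl}_m$ at one real place, and a polynomial $\sz(s)\neq0$, such that $\sz(s)J_a(\Phi',s)$ equals the integral \eqref{naive} for $\sz\Phi'$. This integral over $[\GL_m]$ converges absolutely, also after summation over $a$.
\end{lemma}

\begin{proof}
The kernel attached to a proper parabolic $\wt P=\wt M\wt N$ of $\GL_{m+1}$ is
\[
 h\longmapsto\sum_{y\in\wt{\mathfrak m}_a(F_0)}\int_{\wt{\mathfrak n}(\BA)}\Phi'(h^{-1}(y+y'))\,dy' .
\]
It is left invariant under the unipotent radical of $\wt P\cap\GL_m$. Some block $\GL_I$ of $\wt M$ lies in $\GL_m$, and its center acts on the kernel from the left by the modulus character of $\wt{\mathfrak n}$. Hence the kernel is killed by each central element whose Harish-Chandra polynomial is divisible by $\sum_{i\in I}x_i-c_{\wt P}$, for a suitable constant $c_{\wt P}$. Let $\sz$ correspond to the product of these linear forms and their Weyl conjugates. Then the truncated kernel of $\sz\Phi'$ is the untruncated one. By equivariance, $\sz$ acts on $J_a$ by its value at $\rho\pm2s(1,\dots,1)$, and each factor is non-constant in $s$.
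\end{proof}

We draw three consequences. First, $J_a$ is compatible with charts. We use Cayley charts to define it in the other two models. In the group model this is the distribution of \cite{Zy2}, comp.~\cite{CZ,Lu}. At any given place, a test function is only needed over a neighborhood $\CU$ of $a$; we then require it to become a Schwartz function upon multiplication by any element of $C_c^\infty(\CU)$.

Second, $\sz$ commutes with the Weil representation of $\mathrm{SL}_2(\BA)$ on $\CS(V'(\BA))$. By Poisson summation, the sum of the $J_a$ with fixed $\chi$ is invariant under $\mathrm{SL}_2(F_0)$.

Third, let $a$ be a point of the semi-Lie model of rank $m+1$ with $\xi(a)=\xi_0$. Since $\{q=\xi_0\}=\GL_{m+1}/\GL_m$, we may regard $a$ as a point of the group model of rank $m$. Then
\begin{equation}\label{descent}
 J_a(\Phi',s)=\int_{\GL_m(\BA)\bs\GL_{m+1}(\BA)}J_a\bigl(\Phi'(h^{-1}(\,\cdot\,,e,\xi_0\,{}^te)),s\bigr)\,\eta(h)|h|^{2s}\,dh .
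\end{equation}
Indeed, let $\sz_m$ act through the stabilizer of the point of $\{q=\xi_0\}$. This is an invariant algebraic differential operator. By Frobenius descent, $\sz_{m+1}\sz_m$ acts on both sides of \eqref{descent} by $\sz_{m+1}(s)\sz_m(s)$. For functions in its image, \eqref{descent} is the unfolding of a convergent integral.

For anisotropic $V$ put $J_a^V(\Phi)=\int_{[\U(V)]}\sum_{y\in Y_{V,a}(F_0)}\Phi(h^{-1}y)\,dh$. We will use the following case of the singular transfer. It is proved in \cite[\S13]{CZ} for the Lie model, and Cayley charts carry it to the other two.

\begin{theorem}[Chaudouard--Zydor]\label{cz}
Let $\Phi'=\otimes\Phi'_v$, and let $\Phi'_v$ be a transfer of $(\Phi_{V_v})$ for each $v$, with unit elements at almost all places. Assume that at some real place $\Phi_{V_v}=0$ for all indefinite $V_v$. Then for every $a\in\CA(F_0)$,
\[
 J_a(\Phi',0)=\sum\nolimits_V J_a^V(\otimes_v\Phi_{V_v}),
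\]
where $V$ runs over the global hermitian spaces of dimension $m$.
\end{theorem}

\section{The archimedean comparison}\label{s:arch}

In this section $F/F_0=\BC/\BR$.

\subsection{Thom forms and Green data}

\begin{lemma}\label{reg}
Let a reductive Lie group act properly on a real or complex manifold. Let $(D_0,D)$ be $(d,d)$, or, on forms of type $(k,k)$, one of the pairs $(dd^c,d)$ and $(\partial\oplus\ov\partial,dd^c)$. Let $T$ be an invariant current such that $DT$ is smooth. Then $T=\beta+D_0T'$, where $\beta$ is an invariant smooth form and $T'$ is an invariant current. Both can be taken with support in any given invariant neighborhood of the support of $T$.
\end{lemma}

\begin{proof}
The symbol sequence of $(D_0,D)$ is exact. So, for an invariant metric and suitable $i,j\geq1$, the operator $(D_0D_0^*)^i+(D^*D)^j$ is elliptic. Multiply a parametrix by a cutoff function for the action, and average over the group. This gives an invariant parametrix $Q$ with kernel supported as close to the diagonal as we wish. Then $T=D_0T'+w+(\text{a smooth form})$, where $w=(D^*D)^jQT$. Now $D_0^*w=0$ and $Dw$ is smooth. Hence $w$ is smooth by ellipticity.
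\end{proof}

Let $\sX$ be the space of positive definite real symmetric $m\times m$ matrices $\sh$. Let $R\subset Y'(\BR)\times\sX$ be the submanifold where $\sh\gamma$ is symmetric and $\sh b={}^tc$. In the group model we require instead that $\diag(\xi_0,\sh)\gamma$ be symmetric. The codimension of $R$ is $\dim\sX$. On this side, forms are twisted by the orientation character of the normal bundle of $R$.

Let $V$ have signature $(m-1,1)$, and let $\cD$ be the ball of negative lines $L\subset V$. Put $P=Y_V(\BC)\times\cD$. In the complexification $Y_V(\BC)$, the matrix $g$ satisfies no reality condition, and $u$ and $u^*$ are independent. The holomorphic bundle $\CE=\Hom(L,V/L\oplus\BC)$, of rank $m$, has the section
\[
 \sigma=(\sigma_1,\sigma_2)=(g|_L\bmod L,\ u^*|_L);
\]
in the group model, $\sigma=g|_L\bmod L$. It vanishes transversally along a submanifold $P_0$.

For a closed subspace $Z$ of a scheme or complex space $Y$, let $Y^\sharp\to\BP^1$ denote the deformation to the normal cone. It is $Y\times\BA^1$, with coordinate $\lambda$ on $\BA^1$, completed by the normal cone at $\lambda=\infty$. We apply this to $P_0\subset P$.

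Let $\CU\subset\CA(\BR)$ be open. We consider invariant forms and currents on the part of $Y'(\BR)\times\sX$ over $\CU$, and on the part of $P^\sharp$ over a neighborhood of $Y_V(\BR)_\CU\times\cD$. By the \emph{slice} we mean the locus where $y$ is real and $\sh$, resp.\ $L$, is a fixed base point. A current has \emph{proper support} if its support meets the slice in a set which is proper over $\CU$. A smooth form is \emph{rapidly decreasing} if its coefficients and their derivatives become Schwartz functions on the slice upon multiplication by any element of $C_c^\infty(\CU)$. An invariant current is \emph{tame} if it is a sum of invariant currents of these two kinds.

\begin{definition}
A \emph{Thom form} is a smooth form $\theta=\delta_R+d\kappa$ with $\kappa$ tame. A \emph{Green datum} is a smooth form $\omega=\delta_{P_0\times\BP^1}+dd^c\fkg$ on $P^\sharp$ with $\fkg$ tame.
\end{definition}

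By Lemma \ref{reg}, two Thom forms differ by $d\kappa$, and two Green data by $dd^c\beta$, with $\kappa$ and $\beta$ smooth, invariant and rapidly decreasing.

Our charts preserve both notions. They preserve $P_0$, and Cayley charts preserve $R$. The chart of Lemma \ref{cayley} turns the equation $\sh b={}^tc$ into $\sh Nb={}^tc$, with $N=B(\gamma)\ov{B(\gamma)}$. When $\sh\gamma$ is symmetric, $N$ is self-adjoint and positive for $\sh$. The segment from $N$ to $1$ therefore sweeps out a properly supported invariant homology between the two submanifolds.

An invariant form of degree $\dim\sX$ defines a test function on $Y'(\BR)$, namely the coefficient at the base point of its restriction to $\{y\}\times\sX$. We denote it by the same letter. In the Lie model it is normalized by
\[
 \Orb(a,\theta,s)=\sgn\Delta(y)\,|\Delta^-(y)/\Delta(y)|^s\int_\sX\theta(y)\det(\sh)^{-s},
\]
and in the other models it is defined by transport through a chart. For regular semisimple $y$, the equations of $R$ have exactly one symmetric solution $\sh_y$. Its determinant is $\Delta^-/\Delta$, and its signature is that of $a$. The definite regular semisimple locus of $\CA(\BR)$ is connected. So, by Stokes' theorem, we can coorient $R$ such that \emph{every Thom form is a transfer of $1$ on the definite space and of $0$ on the others}, comp.~\cite{MSY}.

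If $\kappa$ is smooth, the test function of $d\kappa$ is a sum of Lie algebra derivatives of the coefficients of $\kappa$. Hence
\begin{equation}\label{cobound}
 \Orb(a,d\kappa,s)=s\cdot\Orb(a,\ d\log\det\sh\wedge\kappa,\ s),
\end{equation}
and, by equivariance, the same formula holds for $J_a$.

Similarly, an invariant form $\beta$ of degree $2m-2$ on $P^\sharp$ defines, by restriction to $\lambda=0$, a test function on $Y_V(\BR)$ with orbital integrals $\int_\cD\beta(y)$. For regular semisimple $a$ of signature $(m-1,1)$, the section $\sigma$ does not vanish on $\{y\}\times\cD$. We put
\[
 I(a,\omega)=\int_{\cD\times\BC}\log|\lambda|^2\,\omega(y),\qquad\text{so that}\qquad I(a,\omega+dd^c\beta)=I(a,\omega)+\int_\cD\beta(y).
\]
For the other signatures we put $I(a,\omega)=0$.

\begin{definition}
The pair $(\theta,\omega)$ is \emph{balanced} if $\partial\!\Orb(a,\theta)+I(a,\omega)$ vanishes for all regular semisimple $a\in\CU$ which are not positive, and agrees for the positive ones with a smooth function on $\CU$.
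\end{definition}

This condition is preserved by charts, since they change $|\Delta^-/\Delta|$ by a smooth positive function of $a$.

\subsection{Gaussians}
We work in the Lie model. A point $\sh\in\sX$ determines maximal negative subspaces of $(\mathfrak{gl}_m,\tr X^2)$ and of $(V',2q)$: the $\sh$-skew matrices, and the pairs with $\sh b=-{}^tc$. These form Euclidean bundles with invariant connections. The projections $X^-$ and $u^-$ of $X$ and $u=(b,c)$ are sections, with common zero locus $R$.

Let $\theta^1(X)$ and $\theta^2(u)$ be the pullbacks of the Mathai--Quillen forms \cite{MQ}, normalized to be polynomials times $e^{-2\pi|X^-|^2}$ and $e^{-2\pi|u^-|^2}$. A subscript $T$ means that the section is multiplied by $T^{1/2}$. There are forms $\psi^i$ of the same shape with $T\partial_T\theta^i_T=d\psi_T^i$. At transversal zeros, $\theta_T^i$ tends to the current of integration as $T\to\infty$. Hence
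\[
 \theta_t=\theta^1_{t_1}\wedge\theta^2_{t_2},\qquad t=(t_1,t_2),
\]
is a Thom form. Up to an invariant Gaussian factor, it gives the test function of \cite{MSY}.

The total space of a hermitian holomorphic bundle of rank $r$ carries the Mathai--Quillen form $\varphi$, of type $(r,r)$, and a form $\nu$ of type $(r-1,r-1)$, cf.~\cite[\S3]{BGS}, \cite[\S2]{GaS}. We normalize both to be polynomials times $e^{-4\pi|\sigma|^2}$. They satisfy $T\partial_T\varphi_T=-dd^c\nu_T$, and $\int_1^\infty\nu_T\,dT/T$ is a Green current for the zero section with curvature $\varphi$. For a direct sum, $\varphi=\varphi^1\varphi^2$ and $\nu=\nu^1\varphi^2+\varphi^1\nu^2$. For $r=1$, $\nu=e^{-4\pi|\sigma|^2}$.

On $P^\sharp$, the section $\sigma$ becomes a section of $\CE\otimes\CO(-\infty)$. We metrize $\CO(-\infty)$ so that the rational section $1$ has norm at least $1$ everywhere, norm $1$ near $\lambda=0$, and norm $|\lambda|$ near $\infty$. Let $\varphi^i,\nu^i$ denote the pullbacks by $\sigma_i$. Then $\omega_t=\varphi^1_{t_1}\wedge\varphi^2_{t_2}$ is a Green datum.

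For $q(u)=\xi>0$, the zero loci $\sX_u\subset\sX$ of $u^-$ and $\cD_u\subset\cD$ of $\sigma_2$ are the symmetric spaces of rank $m-1$. For $\xi<0$ they are empty. In the coordinates \eqref{blocks}, the first bundle splits over these loci, with its connection, into the two bundles of rank $m-1$. Therefore
\begin{equation}\label{hered}
 \theta^1_{T}|_{\sX_u}=\theta^\flat_{(T,\xi T)},\qquad \varphi^1_T|_{\cD_u}=\omega^\flat_{(T,\xi T)},
\end{equation}
where $\flat$ refers to rank $m-1$, and likewise for the transgression forms. The signs are right because they are determined by the integral over a definite orbit.

\begin{proposition}\label{archAFL}
For all regular semisimple $a$ and all $t$, we have $\partial\!\Orb(a,\theta_t)=-I(a,\omega_t)$. In particular, $(\theta_t,\omega_t)$ is balanced.
\end{proposition}

\begin{proof}
Put $E(a,t)=\partial\!\Orb(a,\theta_t)+I(a,\omega_t)$. We argue by induction on $m$.

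Let $m=1$. By scaling we may take $t_2=1$. Put $\sh=|\sh_y|e^{2r}$. Then
\[
 \Orb(a,\theta,s)=\int_{r\in\BR}2e^{-4\pi w^2}e^{-2sr}\,dw(r),
\]
where $w=\xi^{1/2}\sinh r$ if $\xi>0$, and $w=|\xi|^{1/2}\cosh r$ if $\xi<0$. In the first case the derivative at $s=0$ vanishes. In the second case it is $-8\int_0^\infty\int_{w(r)}^\infty e^{-4\pi x^2}dx\,dr$. Applying $\xi\partial_\xi$ to this gives $4\int_0^\infty we^{-4\pi w^2}dr=e^{-4\pi|\xi|}$. So the derivative is $-\int_1^\infty e^{-4\pi|\xi|T}dT/T=-I(a,\omega)$.

Now let $m\geq2$. By continuity we may assume that $\chi$ is separable.

\emph{Step 1: $E$ is independent of $t_1$.} By scaling, it suffices to differentiate at $t=(1,1)$. Fix $X$ with characteristic polynomial $\chi$. Fix a space $V$ of any signature, and $x\in\Herm(V)$ with the same characteristic polynomial. Put $\alpha=d\log\det\sh\wedge\psi^1(X)$. By \eqref{cobound}, $\partial_{t_1}E=A-A^{\mathrm{un}}$ as functions of $u\in V$, where
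\[
 A(u)=\sgn\Delta(X,u')\int_\sX\alpha\wedge\theta^2(u'),\qquad A^{\mathrm{un}}(u)=\int_\cD\nu^1(x)\wedge\varphi^2(u).
\]
Here $(X,u')$ matches $(x,u)$, and $A^{\mathrm{un}}=0$ unless the signature is $(m-1,1)$. Define $A_\infty$ and $A^{\mathrm{un}}_\infty$ in the same way, with $\delta_{\sX_{u'}}$ and $\delta_{\cD_u}$ in place of $\theta^2$ and $\varphi^2$. By \eqref{hered}, their difference is $(t_1\partial_{t_1}+t_2\partial_{t_2})E$ in rank $m-1$. Hence $A_\infty=A_\infty^{\mathrm{un}}$.

Let $\square$ be the Laplacian of the indefinite form $2q$. At a fixed point of $\sX$, the current $\delta_{\sX_{u'}}$ is a distribution in $u'$, namely $\delta(u'^-)$ times a form-valued polynomial in $u'^+$. The operator $e^{-\square/8\pi}$ turns $\delta(u'^-)$ into the Gaussian, and turns monomials in $u'^+$ into Hermite polynomials. The result is the formula of Kudla and Millson \cite{KM}, which by \cite{Br} gives the Mathai--Quillen form. The same applies on $\cD$. Thus
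\begin{equation}\label{heat}
 \theta^2=e^{-\square/8\pi}\delta_{\sX_{u'}},\qquad \varphi^2=e^{-\square/8\pi}\delta_{\cD_u},
\end{equation}
as functionals on Schwartz functions with compactly supported Fourier transform. On the Fourier side, $e^{-\square/8\pi}$ is multiplication by a function of $q$.

The algebra $\BR[X]$ is a product of copies of $\BR$ and $\BC$. Accordingly $V'$, $V$ and the centralizers of $X$ and $x$ are products of rank one pieces, with quadratic invariants $\fkq_j$. Let $\phi\in\CS(V)$ be a pure tensor with compactly supported Fourier transform. We claim that there is $\phi'\in\CS(V')$, of the same kind, such that $\phi'$ and $e^{-\square/8\pi}\phi'$ are transfers of $\phi$ and $e^{-\square/8\pi}\phi$ for the actions of these tori, and of $0$ for the other pairs $(V,x)$.

At a complex factor the two sides are isomorphic. At a real factor, the orbital integral of the Fourier transform of $\phi_j$ is the restriction to a half-line of some $k\in C_c^\infty(\BR)$. A compactly supported transfer is then $k(bc)$ times a properly supported Thom function, or times its image under $c\mapsto-c$. Since transfer commutes with Fourier transform up to a constant \cite{X}, the claim follows.

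Lebesgue measure on $V$ or $V'$ is the product of Haar measure on the torus and Lebesgue measure in the $\fkq_j$. So $\int_VA\phi$ is a constant times $\int_{V'}(\int_\sX\alpha\wedge\theta^2)\phi'$, and similarly for $A_\infty$, with the same constant. Interchanging the integrations and using \eqref{heat}, we obtain
\[
 \int_VA\,\phi=\int_VA_\infty\cdot e^{-\square/8\pi}\phi=\int_VA^{\mathrm{un}}_\infty\cdot e^{-\square/8\pi}\phi=\int_VA^{\mathrm{un}}\phi .
\]
The interchange is justified as follows. The forms $\alpha$ and $\nu^1(x)$ are invariant up to sign under the centralizer, and rapidly decreasing modulo it. The integral over the centralizer of the absolute value of a Schwartz function is
\[
 O\Bigl((1+|q|)^{-N}\prod\nolimits_j\bigl(1+\bigl|\log|\fkq_j|\bigr|\bigr)\Bigr)
\]
for every $N$, where $j$ runs over the non-compact factors. Each such $\fkq_j$ restricts to a product of two non-zero linear forms on the subspace $u^-=0$. Finally, the majorant norm of $u$ is $2q(u)+2|u^-|^2$. So all the double integrals converge absolutely and define tempered distributions. The functions $\phi$ span a dense subspace, and we conclude that $A=A^{\mathrm{un}}$.

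\emph{Step 2.} By Step 1 we may compute $\partial_{t_2}E$ in the limit $t_1\to\infty$. If $\chi$ has a non-real root, then $|X^-|$ and $|\sigma_1|$ are bounded below, and the limit is $0$. Otherwise take $X$ diagonal. Then $\theta^1_{t_1}$ tends to integration over the diagonal matrices $\sh$, on which $\theta^2$ is a product of rank one forms. Likewise $\varphi^1_{t_1}$ tends to evaluation at the negative eigenline of $x$. By the case $m=1$, the two terms of $t_2\partial_{t_2}E$ tend to $\pm e^{-4\pi t_2|\fkq_j|}$ if $\fkq_j$ is the only negative invariant, and to $0$ if there is no negative invariant or more than one. So they cancel.

Thus $E$ is independent of $t$. As $t_1=t_2\to\infty$, we have $I\to0$, while $\Orb(a,\theta_t,s)$ tends to $1$ for definite $a$ and to $0$ otherwise, locally uniformly in $s$. Hence $E=0$.
\end{proof}

\section{Localized arithmetic intersection numbers}\label{s:loc}

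Let $\CO=O_E\otimes\BZ_{(p)}$. We use the arithmetic Chow groups of \cite{GS} and the height $(\wh x\mid\CY)$ of \cite[\S2.3]{BoGS}, with values in $\BC/\BL$. The class $[\beta]=(0,\beta)$ of a form of top degree has degree $\frac12\int\beta$. Integrals extend over all complex embeddings of $E$.

Let $\CY$ be smooth and projective over $\CO$, of absolute dimension $r$. Let $\CZ\to\CY$ be finite and unramified, with smooth generic fiber. Let $\CE$ be a bundle of rank $r$ on $\CZ$, with a surjection from $\CE^\vee$ to the conormal sheaf. The normal cone $C$ is then a cycle of dimension $r$ in $\CE$. Let $\omega_\infty$ be a closed $(r,r)$-form on $\CE(\BC)$, rapidly decreasing along the fibers, with fiber integral $1$.

Restriction from $\BP(\CE\oplus1)(\BC)$ to $\BP(\CE)(\BC)$ is bijective on $H^{r-1,r-1}$. Hence, modulo $\mathrm{im}\,\partial+\mathrm{im}\,\ov\partial$, the zero section has a unique Green current which has curvature $\omega_\infty$ and restricts to zero on $\BP(\CE)$. We denote by $\hgt(C,\omega_\infty)$ the corresponding height of the closure of $C$.

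Explicitly, the zero section with its Euler--Green current represents the top arithmetic Chern class of the tautological quotient bundle \cite[\S4]{BGS}. Our current differs from that one by a smooth form $\beta$. So $\hgt(C,\omega_\infty)$ is the height with respect to this Chern class, plus $\frac12\int_C\beta$. Such heights require no regularity of $\CZ$ \cite[\S2.4]{GS2}. By uniqueness,
\begin{equation}\label{htvar}
 \hgt(C,\omega_\infty+dd^c\beta)=\hgt(C,\omega_\infty)+\tfrac12\int_{C(\BC)}\beta
\end{equation}
for rapidly decreasing $\beta$.

\begin{lemma}\label{localize}
Let $\CX\subset\CP$ be regular, flat and projective over $\CO$, of codimension $r$. Let $j\colon\CY\to\CP$ be such that $\CZ=j^{-1}(\CX)$ has smooth generic fiber, and let $\CE$ be the pullback of the normal bundle. Let $\fkg^\sharp$ be a compactly supported Green current for $\CX\times\BP^1$ on $\CP^\sharp(\BC)$, with curvature $\omega$. Assume that near $\lambda=0$ it is the pullback of a current $\fkg$ on $\CP(\BC)$. Then
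\[
 \bigl((\CX,\fkg)\bigm|\CY\bigr)=\hgt\bigl(C,j^*(\omega|_{\lambda=\infty})\bigr)+\int_{\CY(\BC)\times\BC}\log|\lambda|\;j^*\omega .
\]
\end{lemma}

\begin{proof}
Let $\wh x=(\CX\times\BP^1,\fkg^\sharp)$, a class on the blow-up of $\CP\times\BP^1$ along $\CX\times\infty$. On the blow-up of $\CY\times\BP^1$ along $\CZ\times\infty$, the divisor of $\lambda$ is $\CY-\ov C-\mathrm{Bl}_\CZ\CY$. Its height is $\int\log|\lambda|\,j^*\omega$, by \cite[Prop.~2.3.1]{BoGS}. Both $\CX\times\BP^1$ and $\fkg^\sharp$ are supported away from $\mathrm{Bl}_\CX\CP$. So the last component has height zero. For the same reason, the restriction of $\wh x$ to the exceptional divisor is the zero section with the normalized Green current.
\end{proof}

We will obtain $\fkg^\sharp$ as a Poincar\'e series. Consider a submanifold of a symmetric domain which is homogeneous under a group $H$. By Lemma \ref{reg}, it has an $H$-invariant Green current $\fkg_0$ with compact support modulo $H$. Any such current extends to one of the same kind on the deformation space, constant near $\lambda=0$. Indeed, take any invariant Green current there with compact support modulo $H$. On $|\lambda|<2$, write its difference from $\fkg_0$ as $\beta+\partial T+\ov\partial T'$. Then subtract this expression, with $\beta,T,T'$ multiplied by a cutoff function of $\lambda$.

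\section{Cycles on semi-global integral models}\label{s:cyc}

\subsection{The geometric terms}
Let $\BV$ be a totally positive definite incoherent hermitian space of rank $m$ over $\BA_F$, with a self-dual lattice at $p$. For $v\mid\infty$, let $V^{(v)}$ be the nearby space of signature $(m-1,1)$ at $v$. It is anisotropic, since $F_0\ne\BQ$.

Let $\CM=\CM_K(\BV)$ be the model over $\CO$ from \cite[\S4.1]{RSZ}, parametrizing pairs $(A_0,A)$ with additional structure. It lies over the finite \'etale moduli space $\CM_0$ of $A_0$. We take $K^p$ small and add a level structure to $A_0$, so that $\CM$ is a smooth projective scheme of absolute dimension $m$. We multiply all degrees by
\[
 \varrho=\vol(K)\big/\bigl([E:F]\deg\CM_0\bigr),
\]
which makes them independent of the levels. At an embedding of $E$ above $v$, the space $\CM(\BC)$ is the product of $\CM_0(\BC)$ and $\U(V^{(v)})(F_0)\bs\cD\times\U(\BV_f)/K$, cf.~\cite[Prop.~3.7]{RSZ}. At conjugate embeddings we use conjugate forms.

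Consider the semi-Lie or the group model. Let $a\in\CA(F_0)$, and let $\Phi$ be the characteristic function of a $K$-stable compact open subset of $Y_\BV(\BA^p_f)$. Test functions away from $p$ are always completed by the standard function at $p$. Let $\CZ_a(\Phi)\to\CM$ parametrize the following objects $y$, with invariants $a$ and with image in the support of $\Phi$ under the level structure.
\begin{itemize}
\item In the semi-Lie model, $y=(g,u)$, with $g\in\End_{O_F}(A)\otimes\BZ_{(p)}$ unitary and $u\in\Hom_{O_F}(A_0,A)\otimes\BZ_{(p)}$.
\item In the group model, $y\in\End_{O_F}(A_0\times A)\otimes\BZ_{(p)}$ is unitary, the polarization of $A_0$ being multiplied by $\xi_0$.
\end{itemize}
By rigidity and the positivity of the Rosati involution, this morphism is finite and unramified, and $\CZ_a(\Phi)$ is empty unless $a$ is positive.

At the distinguished embedding of $F$, the de Rham realization of $\Hom(A_0,A)$ is a bundle $\CV$ of rank $m$ on $\CM$, whose Hodge filtration is a line $\CL$. By Grothendieck--Messing theory, $y$ lifts over a square-zero thickening if and only if the section $\sigma$ of $\CE=\Hom(\CL,\CV/\CL\oplus\CO)$, formed with the crystalline extension of $y$, vanishes. This gives a surjection from $\CE^\vee$ to the conormal sheaf of $\CZ_a(\Phi)$.

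Over $\BC$, and up to the factor $\CM_0(\BC)$, the space $\CZ_a(\Phi)$ is the zero locus of $\sigma$ on
\[
 U_a=\U(V^{(v)})(F_0)\big\bs\bigl\{(y,L,h)\in Y_{V^{(v)},a}(F_0)\times\cD\times\U(\BV_f)/K\bigm|\Phi(h^{-1}y)=1\bigr\}.
\]
This locus is smooth. Indeed, a unitary $g$ which fixes a negative line is semisimple, and $\sigma$ cuts out the reduced ball of negative lines in one eigenspace which are orthogonal to $u$, resp.\ $e$.

\begin{definition}
Let $\omega=(\omega_v)_{v\mid\infty}$ be Green data near $a$, and let $C$ be the normal cone of $\CZ_a(\Phi)$. We put
\[
 \Int_a(\Phi,\omega)=\varrho\Bigl(\hgt(C,\omega|_{\lambda=\infty})+\int_{U_a\times\BC}\log|\lambda|\;\omega\Bigr)\in\BC/\BL,
\]
where the integral is summed over all complex points of $\CM_0$. We extend this linearly to $\ov\BQ$-valued $\Phi$.
\end{definition}

The integral converges, because $\CM(\BC)$ is compact, the $y$ run through lattice points, and $\omega$ is smooth and rapidly decreasing on the manifold $U_a^\sharp$. If $a$ is not positive, then $\Int_a$ is a well-defined complex number. The functional $\Int_a$ is invariant under $\U(\BV_f^p)$.

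Write $J_a^{(v)}=J_a^{V^{(v)}}$, with the constant function $1$ at the infinite places other than $v$. If $\omega'$ is obtained from $\omega$ by adding $dd^c\beta$ at $v$, then
\begin{equation}\label{variation}
 \Int_a(\Phi,\omega')=\Int_a(\Phi,\omega)+J^{(v)}_a(\beta\otimes\Phi).
\end{equation}
Indeed, by the Poincar\'e--Lelong formula on $U_a^\sharp$, the integral changes by $\frac12\int_{U_a}\beta-\frac12\int_C\beta$. The second term cancels against \eqref{htvar}, and there are $2[E:F]$ embeddings of $E$ above $v$.

\begin{lemma}\label{geomcayley}
The chart of Lemma \ref{cayley} identifies $\Int_a$ for the group model with the corresponding term of the semi-Lie model.
\end{lemma}

\begin{proof}
The formulas of Lemma \ref{cayley}(1) identify the two moduli problems over $\CM$. In the group model, $\sigma=(g_1|_\CL,c|_\CL)$. We have
\[
 g^\flat|_\CL=g_1|_\CL+\mu b\cdot c|_\CL\pmod\CL,\qquad u^*g^\flat|_\CL=\mu'c|_\CL .
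\]
Modulo the square of the ideal of $\CZ_a$, the two sections are therefore related by a product of triangular automorphisms of $\CE|_{\CZ_a}$. Their diagonal entries are made of $1$, $\mu'$, and the eigenvalue of $g^\flat$ on $\CL$, all of which are units. Over $\BC$, this automorphism is the one which the chart induces on the normal bundles of $P_0$. So the cones and the forms correspond.
\end{proof}

\subsection{Intersection with special divisors}
Consider the semi-Lie model. Fix $\chi$ and a Cayley chart containing it. For $t=(t_v)_{v\mid\infty}$, let $(\theta_t,\omega_t)$ now denote the Gaussians with parameters $(1,t_v)$ in this chart. Let $\Int(\chi,\xi,\Phi,t)$ be the sum of $\Int_a(\Phi,\omega_t)$ over all $a$ above $(\chi,\xi)$. Only finitely many positive $a$ contribute, and the other terms form an absolutely convergent series of complex numbers.

For $\phi\in\CS(\BV^p_f)$ and $\xi\neq0$, let $\wh Z(\xi,\phi,t)$ be the Kudla--Rapoport divisor with Kudla's Green function $\sum_{q(u)=\xi}\phi(h^{-1}u)\int_{t_v}^\infty\nu^2_T(u)\,dT/T$. For $\xi=0$, equip the zero section of $\CL^\vee$ with the Green function $\int_{t_v}^\infty\nu_T\,dT/T$, pull this class back along the zero section, and multiply by $\phi(0)$. In all cases $\wh Z$ lifts the $\xi$-th coefficient of Kudla's generating series, and its curvature is $\sum_{q(u)=\xi}\phi(h^{-1}u)\varphi^2_{t_v}(u)$.

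Suppose that $m\geq2$ and that $\xi$ is a totally positive $p$-unit. Write $\BV=\BA_Fe\oplus\BV^\flat$, with $q(e)=\xi$ and $e$ integral at $p$. Let $h_i^{-1}e$ represent the $K^p$-orbits of vectors of norm $\xi$ in $\BV_f^p$, and let $K_i=h_iKh_i^{-1}\cap\U(\BV^\flat_f)$. We define a test function for the group model of $\BV^\flat$ by
\[
 \Phi^\flat(g)=\sum_i\frac{\vol(K)}{\vol(K_i)}\,\Phi\bigl(h_i^{-1}(g,e)\bigr).
\]
Its orbital integral at $g$ is that of $\Phi$ at $(g,e)$.

\begin{proposition}\label{product}
Let $f\in C_c^\infty(\U(\BV^p_f))$. For $K^p$ small, there is a class $\wh C=\wh C(\chi,f)$ of codimension $m-1$ on $\CM$ with the following properties.
\begin{enumerate}
\item For all $\xi,\phi,t$, we have $\Int(\chi,\xi,f\otimes\phi,t)=\varrho\,\wh\deg\bigl(\wh C\cdot\wh Z(\xi,\phi,t)\bigr)$.
\item If $m\geq2$ and $\xi$ is a totally positive $p$-unit, then
\[
 \Int(\chi,\xi,f\otimes\phi,t)=\sum_{a\mapsto\chi}\Int_a\bigl((f\otimes\phi)^\flat,\omega^\flat\bigr)+o(t).
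\]
Here the sum refers to the group model of $\BV^\flat$, the datum $\omega^\flat$ is as in \eqref{hered}, and $o$ is a continuous complex function which tends to $0$ when all $t_v\to\infty$.
\item The generic fiber of $\wh C$ has the same degree on all geometric connected components.
\end{enumerate}
\end{proposition}

\begin{proof}
As at the end of Section \ref{s:loc}, choose an invariant Green current for the diagonal of $\cD\times\cD$ and extend it to the deformation space. Its Poincar\'e series defines a class $\wh\Delta$ on $\CM\times\CM$. Let $\omega_\Delta$ be the pullback of its curvature under $(g,L)\mapsto(L,gL)$. By Lemma \ref{reg}, near $\chi$ we have $\varphi^1=\omega_\Delta+dd^c\beta_1$, with $\beta_1$ rapidly decreasing.

Consider the elements $g$ in the support of $f$ which occur at a fixed point of the Hecke correspondence, or for which $\omega_\Delta(g)\neq0$. Their characteristic polynomials are bounded at all places, so they are finite in number. Multiplying $f$ by the characteristic function of a neighborhood of $\chi$ at one finite place, we may assume that only $\chi$ occurs. Let $\CY\to\CM\times\CM$ be the Hecke correspondence of $f$. It is a linear combination of finite \'etale covers of $\CM$. Put
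\[
 \wh C_0=\mathrm{pr}_{1*}(\wh\Delta|_\CY),\qquad \wh C=\wh C_0+\Bigl[\sum\nolimits_{g\mapsto\chi}f(h^{-1}gh)\,\beta_1(g)|_{\lambda=0}\Bigr].
\]
These classes are compatible with shrinking $K^p$.

(1) Let $\xi\neq0$. By linearity we may assume that $\phi$ is the characteristic function of a small coset. Two homomorphisms $A_0\to A$ of norm $\xi$ in this coset are then equal, by positivity. So the Kudla--Rapoport divisor $\CZ$ is a closed subscheme of $\CM$. Let $\CN=\CO(\CZ)$, with its canonical section. On a small neighborhood $|\sigma_2|\le\epsilon$ of $\CZ(\BC)$, this pair is isomorphic to $(\CL^\vee,\sigma_2)$. We transport the metric, and extend it so that the section has norm greater than $\epsilon$ elsewhere. For $\xi=0$, let $\CN=\CL^\vee$, with the zero section.

Multiply the Gaussian Green function on $\CN^\sharp=\CN\otimes\CO(-\infty)$ by a cutoff function of the norm, supported in norm less than $\epsilon$. Let $\omega_2$ be the resulting curvature, and let $\wh Z_0$ be the resulting class on $\CM$. Then $\varphi^2_t=\omega_2+dd^c\beta_2$ with $\beta_2$ smooth, and $\wh Z=\wh Z_0+[\sum_u\phi(h^{-1}u)\beta_2(u)]$.

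We apply Lemma \ref{localize} with $\CP=\BP(\CN\oplus1)\times\CM$, with $\CX$ the zero section over the diagonal, and with $\CY$ mapped to $\CP$ by means of the section of $\CN$. For $\fkg^\sharp$ we take the star product of the two Green currents. After unfolding the Poincar\'e series, we obtain
\[
 \varrho\,\wh\deg(\wh C_0\cdot\wh Z_0)=\sum_{a\mapsto(\chi,\xi)}\Int_a(f\otimes\phi,\ \omega_\Delta\wedge\omega_2).
\]
Now $\omega_t=\omega_\Delta\wedge\omega_2+dd^c\beta$, with $\beta=\beta_1\varphi_t^2+\omega_\Delta\beta_2$. Also, $\wh C\cdot\wh Z-\wh C_0\cdot\wh Z_0$ is the class of the Poincar\'e series of $\beta$. So (1) follows from \eqref{variation}.

(2) The product in (1) is the height $(\wh C\mid\CZ)$ plus half the integral of the Green function against the curvature of $\wh C$. This integral tends to $0$ by dominated convergence. A homomorphism of $p$-unit norm splits off $A_0$ from $A$. Hence $\CZ$ is the sum of the $\CM_{K_i}(\BV^\flat)$, with weights $\phi(h_i^{-1}e)$. Now apply Lemma \ref{localize} to the diagonal and the part of $\CY$ over $\CM_{K_i}(\BV^\flat)$, and use \eqref{variation} and \eqref{hered}.

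(3) The generic fiber of $\CM$ is the product over $F$ of that of $\CM_0$ with the canonical model of the Shimura variety of $\U(\BV)$, cf.~\cite[Rem.~3.2]{RSZ}. The class $\Delta\cdot\CY$ comes from the second factor. The geometric components of that factor form a quotient of the group of norm one ideles, and the Galois group of $F$ acts on them through $x\mapsto(x/\ov x)^{\pm1}$. This action is transitive by Hilbert's Theorem 90.
\end{proof}

We write $\deg_\chi f$ for $\varrho$ times the total degree of the generic fiber of $\wh C$. It is linear in $f$ and invariant under conjugation. For a test function $\Phi$, let $\deg_\chi\Phi\in\CS(\BV_f^p)$ be the function $u\mapsto\deg_\chi\Phi(\cdot,u)$.

Call $g_0\in\U(V^{(v)})(F_0)$ \emph{good} if it stabilizes the lattice at $p$, fixes a point of $\cD$, and has irreducible characteristic polynomial $\chi$. Good elements exist by weak approximation; irreducibility can be imposed at an auxiliary split place. For separable $\chi$, the degree counts reduced isolated fixed points. Hence $\deg_\chi f>0$ if $g_0$ is good, $f\geq0$ and $f(g_0)>0$.

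\section{Comparison of the geometric terms}\label{s:comp}

\subsection{The statement}
An \emph{admissible pair} $(\Phi,\Phi')$ for $\BV$ is a linear combination of pairs of $\ov\BQ$-valued pure tensors on $Y_\BV(\BA_f^p)$ and $Y'(\BA_f^p)$, such that each $\Phi'_w$ is a transfer of $\Phi_w$ and of $0$ for the other hermitian space.

\begin{theorem}\label{terms}
Consider the semi-Lie or the group model, of any rank. Let $(\Phi,\Phi')$ be admissible, let $a\in\CA(F_0)$, and let $(\theta_v,\omega_v)_{v\mid\infty}$ be balanced pairs near $a$. Then
\[
 D_a:=\Int_a(\Phi,\omega)+\partial J_a(\theta\otimes\Phi')
\]
vanishes in $\BC/\BL$.
\end{theorem}

The proof occupies this section. We first record two consequences of Theorem \ref{cz}. Since $\BV$ is incoherent,
\begin{equation}\label{incoh}
 J_a(\theta\otimes\Phi',0)=0 .
\end{equation}
Moreover, for totally definite $V$ the distribution $J_a^V$ is a finite sum with rational coefficients. So for any $\ov\BQ$-valued test function $\Psi'$ on $Y'(\BA_f)$,
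\begin{equation}\label{alg}
 J_a(\theta\otimes\Psi',0)\in\ov\BQ,\quad\text{and it vanishes unless $a$ is positive.}
\end{equation}

\begin{lemma}\label{indep}
The element $D_a$ is independent of the balanced pairs. More precisely, under a change of balanced pairs, the complex number in \eqref{variation} is the negative of the change in $\partial J_a$. If $a$ is not positive, then $D_a=0$ in $\BC$.
\end{lemma}

\begin{proof}
Replace $(\theta_v,\omega_v)$ by $(\theta_v+d\kappa,\omega_v+dd^c\beta)$ at one place. By \eqref{cobound}, $\partial J_a$ changes by the value at $s=0$ of $J_a$, taken with $\Psi=d\log\det\sh\wedge\kappa$ at $v$. Both pairs are balanced. So $\Psi$ is a transfer of $-\beta$ in signature $(m-1,1)$, of a smooth function in signature $(m,0)$, and of $0$ in the other signatures. No global space has finite part $\BV_f$ and is totally positive definite. Hence, by Theorem \ref{cz}, the change is $-J_a^{(v)}(\beta\otimes\Phi)$.

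Suppose that $a$ is not positive at $v$. Use Gaussians at $v$, and let $t_1=t_2\to\infty$. Over a neighborhood of $a$, the sections $(X^-,u^-)$ and $\sigma$ are bounded away from zero. So the test function tends to $0$ in the Schwartz topology. Only $v$ contributes to $\Int_a$, and this contribution also tends to $0$.
\end{proof}

By Lemmas \ref{cayley}, \ref{geomcayley} and \ref{indep}, each $D_a$ of the group model with $p$-integral $a$ equals a term $D_{a^\flat}$ of the semi-Lie model of the same rank. The other terms vanish for reasons of support. So it suffices to treat the semi-Lie model.

Let $D(\chi,\xi)=D(\chi,\xi,\Phi,\Phi')$ be the sum of the $D_a$ above $(\chi,\xi)$. It is a finite sum, by Lemma \ref{indep}. We can isolate any one of its terms by multiplying $\Phi$ and $\Phi'$ by a locally constant function of $a$ at one finite place. So it suffices to prove that all $D(\chi,\xi)$ vanish.

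We will twice use the following remark. Since $\BL$ is countable, a continuous function of $t$ which is constant modulo $\BL$ is constant.

\subsection{Rank one, descent and modularity}

\begin{lemma}\label{rankone}
If $m=1$ and $\xi\neq0$, then $D(\chi,\xi)=0$.
\end{lemma}

\begin{proof}
There is just one $a$, and it is regular semisimple. We may assume that it is positive and $p$-integral, and that $\Phi$ is a pure tensor. Since $\BV$ is incoherent, some finite $\BV_w$ does not represent $\xi$, and there $\Orb(a,\Phi'_w,0)=0$. So the archimedean derivatives contribute nothing, and the derivatives at $w\nmid p$ contribute elements of $\BL$.

Let $v\mid p$ be inert with $\ord_v\xi$ odd, and let $q_v$ be the cardinality of the residue field. Up to a factor $c^s$ with $c>0$, the local orbital integral is $\sum_{i=0}^{\ord_v\xi}(-1)^iq_v^{2is}$. Hence
\[
 \partial J_a\equiv-\sum_v(\ord_v\xi+1)\log q_v\prod_{w\neq v,\ w<\infty}\Orb(a,\Phi_w'\,,0),
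\]
where $v$ runs over these places.

On the geometric side, $U_a$ is empty. So $\Int_a$ is the normalized degree of the finite scheme $\CZ_a(\Phi)$. This scheme is supported above the same places $v$, where $\Hom(A_0,A)\otimes\BQ$ is the definite nearby space. By Gross \cite{Gr}, its local rings have length $(\ord_v\xi+1)/2$. By uniformization, the weighted number of geometric points over each place of $E$ above $v$ is $\deg\CM_0/\vol(K)$ times the product of orbital integrals above, cf.~the proof of \cite[Th.~8.15]{RSZ}. Finally, the logarithms of the residue cardinalities of these places add up to $2[E:F]\log q_v$.
\end{proof}

\begin{lemma}\label{desc}
Let $m\geq2$, and let $\xi$ be a totally positive $p$-unit. Then $D(\chi,\xi)=\sum_{a\mapsto\chi}D_a$, where the sum refers to the group model of $\BV^\flat$ and to an admissible pair $(\Phi^\flat,\Phi'^\flat)$.
\end{lemma}

\begin{proof}
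We apply \eqref{descent} to $\theta_t\otimes\Phi'$. At $p$ the integration turns the standard function into the standard function. At the other finite places it is a finite sum. It yields a function $\Phi'^\flat_s$ such that $(\Phi^\flat,\Phi_0'^\flat)$ is admissible. Its derivative at $s=0$ is a finite sum $\sum_{\ell\neq p}\Psi'_\ell\log\ell$, with $\ov\BQ$-valued $\Psi'_\ell$.

At a real place, by equivariance under the orthogonal group, we may integrate over the elements $h$ with $h^{-1}=\left(\begin{smallmatrix}r&k\\0&1\end{smallmatrix}\right)$ and $r>0$. The section $u^-$ is then a constant multiple of $(r-\xi/r,\ \xi k/r)$, which is a semi-algebraic diffeomorphism onto $\BR^m$. In this coordinate, $\theta^2_{t_v}$ converges to the delta form at the origin, against smooth functions of moderate growth. By \eqref{hered}, the descended function therefore tends to $\xi^{-s}\theta^\flat$ in the Schwartz topology, locally uniformly in $s$.

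Now let $t\to\infty$ and differentiate at $s=0$. By \eqref{incoh} and \eqref{alg}, the limit of $\sum_a\partial J_a(\theta_t\otimes\Phi')$ is congruent modulo $\BL$ to $\sum_{a\mapsto\chi}\partial J_a(\theta^\flat\otimes\Phi_0'^\flat)$. The pair $(\theta^\flat,\omega^\flat)$ is balanced, and $D(\chi,\xi)$ is independent of $t$. So the lemma follows from Proposition \ref{product}(2).
\end{proof}

We say that a finite family $(\chi_i,\Phi_i,\Phi'_i)$, with admissible pairs, has \emph{degree zero} if $\sum_i\deg_{\chi_i}\Phi_i=0$ in $\CS(\BV^p_f)$.

\begin{lemma}\label{modular}
For a family of degree zero and a $\ov\BQ$-linear map $\pi\colon\BC/\BL\to\ov\BQ$, the series
\[
 \sum_{\xi\in F_0}\pi\Bigl(\sum_iD(\chi_i,\xi,\Phi_i,\Phi_i')\Bigr)e^{2\pi\sqrt{-1}\tr(\xi\tau)}
\]
is a holomorphic Hilbert modular form of parallel weight $m$ and of level prime to $p$.
\end{lemma}

\begin{proof}
Use the Gaussians with $t=\mathrm{Im}\,\tau$. The form $e^{-2\pi q}\theta^2$ has weight $m$ under the Weil representation \cite{KM}, and the standard function is spherical at $p$. By the second consequence of Lemma \ref{center}, the generating series of the analytic terms transforms with weight $m$ under a congruence subgroup of level prime to $p$.

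By Proposition \ref{product}(1), the generating series of the geometric terms is a finite sum of series with coefficients $\varrho\,\wh\deg(\wh C\cdot\wh Z(\xi,\phi,t))$. Here we may assume that the functions $\phi$ are linearly independent. Then each $\wh C$ has degree zero on every geometric component, by Proposition \ref{product}(3). Choose a smooth form $\beta$ such that $\wh C-[\beta]$ has curvature zero.

The contribution of $[\beta]$ is the integral of $\beta$ against the Kudla--Millson theta series, which has weight $m$. The pairing with $\wh C-[\beta]$ factors through $\Pic(\CM)$. This is the Picard group of the generic fiber, since $\CM$ is smooth and proper over a semi-local Dedekind ring. We lift the resulting linear map from $\BC/\BL$ to $\BC$. By Liu's theorem \cite[Th.~3.5]{Liu}, any linear functional on this Picard group sends Kudla's generating series to a holomorphic modular form of weight $m$, whose level is that of $\phi$.

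We have thus found a function of weight $m$ whose Fourier coefficients are continuous in $t$ and reduce to $\sum_iD(\chi_i,\xi)$. By Lemma \ref{indep}, these coefficients are independent of $t$. So the function is holomorphic, and it is a modular form by Koecher's principle. The space of such forms has a basis with algebraic Fourier coefficients \cite{Sh}. We may therefore apply $\pi$ to the coefficients.
\end{proof}

For a modular form of level prime to $p$, its \emph{unit part} is the subseries over the $p$-units $\xi$. It is a linear combination of translates of the form, so it is modular of the same weight. If the weight is positive and the unit part vanishes, then the form vanishes \cite[Lem.~13.6]{Z21}.

\begin{lemma}\label{nonzero}
Fix $\BV$ and $\xi$. Assume that $\sum_iD(\chi_i,\xi,\Phi_i,\Phi_i')=0$ for all families of degree zero.
\begin{enumerate}
\item If $\xi\neq0$ and $m\geq2$, then all $D(\chi,\xi)$ vanish.
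\item If $\xi=0$, there is $c(\BV)\in\BC/\BL$ such that $D(\chi,0)=c(\BV)\deg_\chi\Phi(\cdot,0)$ for all $\chi$ and all admissible pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
By assumption, $D(\chi,\xi)=\CT(\deg_\chi\Phi)$ for a linear map $\CT\colon\CS(\BV_f^p)\to\BC/\BL$. It is defined everywhere because good elements exist, and it is $\U(\BV^p_f)$-invariant. It is supported on $\{q=\xi\}$: if some $\Phi_w$ vanishes there, then we can choose $\Phi'_w$ with the same property.

(1) The set $\{q=\xi\}$ is homogeneous. So $\CT$ is a multiple of its invariant measure. Let $g_0$ be good, and let $\Phi\geq0$ be positive at $(g_0,u_0)$, where $q(u_0)=\xi$. Only finitely many $a$ above $(\chi,\xi)$ contribute to $D$. At a finite place $w$, the invariants of $(g_0,u)$ take infinitely many values for $u$ near $u_0$ with $q(u)=\xi$. So we can cut off $\Phi$ and $\Phi'$ away from those finitely many $a$, while keeping the integral of $\deg_\chi\Phi$ positive. Hence $\CT=0$.

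(2) Let $\epsilon\in F_0$ be a totally positive $p$-unit. Multiplication of $u$, $b$ and $c$ by $\epsilon$ is an automorphism of all our data, except that it multiplies $t$ by $\epsilon^2$. By Lemma \ref{indep}, $\CT$ is invariant under this dilation.

Fix $w$ and $\phi^w$. Let $\epsilon$ generate a non-trivial power of the prime ideal of $w$, and let it be so close to $1$ at the other bad places that it fixes $\phi^w$. Then $\CT(\,\cdot\otimes\phi^w)$ is an invariant distribution on the null cone of $\BV_w$, and it is fixed by a dilation with $|\epsilon|_w\neq1$. We claim that it is supported at $0$.

Let $m\geq2$. The invariant measure on the open orbit, if there is one, is homogeneous of degree $2m-2\ne0$, so it does not occur. For split $w$ there are two further non-zero orbits, isomorphic to $F_{0,w}^m\smallsetminus0$, and these carry no invariant distribution. Let $m=1$. Then we may assume that $w$ is split. The value on the characteristic function of $\mathfrak p_w^i\times\mathfrak p_w^j$ depends only on $i+j$, and it is periodic. Its successive differences are constant, and give the multiples of Haar measure on the two punctured axes. So these vanish. This proves the claim, and (2) follows.
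\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{terms}]
Let $(H_m)$ be the assertion that $D(\chi,\xi)=0$ for all $\xi\neq0$ and all data of rank $m$. Lemma \ref{rankone} gives $(H_1)$. Assume $(H_m)$. We will show that also $D(\chi,0)=0$ in rank $m$, and then that $(H_{m+1})$ holds.

For a family of degree zero in rank $m$, the modular form of Lemma \ref{modular} is constant, and hence zero. So Lemma \ref{nonzero}(2) applies, and gives a constant $c(\BV)$ for each $\BV$ of rank $m$.

Now consider data of rank $m+1$ and a totally positive $p$-unit $\xi$. By Lemmas \ref{desc} and \ref{cayley}, $D(\chi,\xi)$ is a sum of terms $D_{a^\flat}$ of rank $m$. By $(H_m)$ and Lemma \ref{indep}, such a term vanishes unless $a^\flat$ comes from a pair $(g^\flat,0)$. Such pairs correspond to the matrices $\diag(d,g^\flat)$. Therefore
\begin{equation}\label{unit}
 D(\chi,\xi)=c(\BV^\flat)\sum_{\substack{d\in F,\ d\ov d=1\\ \chi(d)=0}}\deg_{\chi/(T-d)}\Phi^\flat\bigl(\diag(d,\cdot\,)\bigr).
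\end{equation}
In particular, this vanishes when $\chi$ is irreducible.

Let $\BV$ have rank $m$, and put $\BV^+=\BA_Fe_1\oplus\BV$ with $q(e_1)=1$. Let $g^\flat$ be good for $\BV$. Let $d=\pm1$ be different from its eigenvalues. Let $\chi$ be the characteristic polynomial of $g_0=\diag(d,g^\flat)$. Since $\chi$ is separable, the $K^p$-conjugacy class of $g_0$ is open among the adelic elements with characteristic polynomial $\chi$. Choose $f$ whose restriction to these elements is the characteristic function of this class. Choose a $K^p$-invariant $\phi\geq0$ with $\phi(e_1)>0$.

We evaluate \eqref{unit} for $\Phi=f\otimes\phi$. Only eigenvectors of $g_0$ of norm $\xi$ contribute. When $m=1$, the eigenline $\BV^p_f$ contains no such vector, since $\BV$ is incoherent. The eigenline spanned by $e_1$ contains one exactly when $\xi=x\ov x$ for some $x\in F$, by the Hasse norm theorem. In that case we may take $e=xe_1$ and $\BV^\flat=\BV$. The degree in \eqref{unit} is then a fixed positive multiple of the orbital integral of $\Phi$ at $(g_0,xe_1)$. Hence
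\[
 D(\chi,\xi)=c(\BV)\,c_0\,r(\xi),\qquad r(x\ov x)=\int_{\U(1)(\BA_f^p)}\phi(hxe_1)\,dh,
\]
where $c_0>0$ is a rational number independent of $\xi$, and $r(\xi)=0$ if $\xi$ is not a norm. The $r(\xi)$ are the coefficients of the unit part of a theta series of weight one, averaged over $[\U(1)]$. Moreover $r(1)>0$.

Choose an irreducible $\chi_1$ of degree $m+1$, and $f_1$ with $\deg_{\chi_1}f_1=-\deg_\chi f$. Then $(\chi,f\otimes\phi)$ and $(\chi_1,f_1\otimes\phi)$, with any transfers, form a family of degree zero. By Lemma \ref{modular} and \eqref{unit}, $\pi(c(\BV))$ times a non-zero form of weight one is a form of weight $m+1\geq2$. So $\pi(c(\BV))=0$ for every $\pi$, that is, $c(\BV)=0$. This proves the theorem in rank $m$.

Now \eqref{unit} vanishes for all data. So, for families of degree zero in rank $m+1$, the form of Lemma \ref{modular} has zero unit part, and it is therefore zero. Lemma \ref{nonzero}(1) then gives $(H_{m+1})$.
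\end{proof}

\section{The arithmetic intersection pairing}\label{s:main}

We return to the setting of the Introduction. We use the group model of rank $m=n-1$, with $\BV$ the incoherent space attached to $W^\flat$. Let $\CM^\flat$ and $\CM$ be the models for $W^\flat$ and $W$, with levels $K^\flat\subset K$. The product $\CP=\CM^\flat\times_{\CM_0}\CM$ is regular and proper over $\CO$, by \cite[Ths.~4.1, 4.7]{RSZ}. The cycle $z$ is $\vol(K^\flat)$ times the graph of $\CM^\flat\to\CM$.

Let $\cD^\flat\subset\cD$ be the two balls. Fix a $\U(n-2,1)$-invariant Green current $\fkg_0$ for the diagonal $\cD^\flat\subset\cD^\flat\times\cD$, with compact support modulo the group. Its Poincar\'e series defines $\wh z=(z,\fkg_z)$. As in \cite[\S8]{RSZ}, with volume $1$ for the maximal compact subgroup of the auxiliary torus, we put
\[
 \Int(f)=\frac{(\wh R(f)\wh z,\wh z)_{\mathrm{GS}}}{[E:F]\deg\CM_0}\in\BC/\BL .
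\]
The classes $\wh z$ are compatible with push-forward in the level. So we may shrink the level away from $p$.

For a function $f'$ on $G'$, local or adelic, define a function on $S_n$ by
\[
 \wt f'_s(g\ov g^{-1})=\int_{\mathrm{Res}_{F/F_0}\GL_{n-1}}\int_{\GL_n}f'(h^{-1},h^{-1}gx)\,\wt\eta(gx)^{k}\,|h|_F^s\,dx\,dh,
\]
where $k\in\{0,1\}$ is congruent to $n-1$ modulo $2$. Then $J(f',s)=\sum_aJ_a(\wt f_s',s)$, cf.~\cite{Zy2,Lu}. For a function $f'$ on $G'(\BA_f)$, the hypothesis of Theorem \ref{main} means the following:
\begin{itemize}
\item $f'$ is $\ov\BQ$-valued, and away from $p$ the pair $(\wt f,\wt f_0')$ is admissible;
\item at $p$, the function $\wt f_s'$ is the standard function for all $s$.
\end{itemize}
At a hyperspecial place the second condition holds for the unit element. In general it holds for the product of the unit element of $\GL_{n-1}$ with a suitable function on $\GL_n$. So every $f$ has such a transfer.

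\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega_z$ be the curvature of $\wh z$. Then
\[
 (\wh R(f)\wh z,\wh z)_{\mathrm{GS}}=(\wh z\mid R(f)z)+\tfrac12\int R(f)\fkg_z\wedge\omega_z .
\]
Choose a compactly supported cutoff function $c$ for the action of $\U(n-2,1)$ on the support of $\fkg_0$. Let $\omega^0$ be the curvature of $\fkg_0$. Then $g\mapsto\int g^*(c\fkg_0)\wedge c\,\omega^0$ is a smooth compactly supported function on $\U(n-2,1)\times\U(n-1,1)$. Unfolding both Poincar\'e series, we see that the second term contributes $\sum_vJ^{(v)}(\psi^0_v\otimes f)$ to $\Int(f)$, where $\psi_v^0$ is the contraction of this function to $\U(n-1,1)$.

We turn to the first term. The cycle $R(f)z$ is a linear combination of finite \'etale covers of $\CM^\flat$, mapped to $\CP$ by Hecke translation. On such a cover, the preimage of $z$ parametrizes unitary elements of $\End_{O_F}(A_0\times A^\flat)\otimes\BZ_{(p)}$, and the total weight is $\wt f$. (The two usual conventions for $R(f)$ are adjoint, so they give the same $\Int(f)$.)

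The normal bundle of $z$ is the tangent bundle of $\CM$ along $\CM^\flat$. There the line $\CL$ lies in the principally polarized factor. So the Hodge filtration at the conjugate embedding is the annihilator of $\CL$, even at an almost self-dual place, and deformations correspond to lifts of $\CL$. Thus the normal bundle is $\CE$, and its map to the conormal sheaf is the one from Section \ref{s:cyc}.

Extend $\fkg_0$ to the deformation space. Pull back its curvature by $(g,L)\mapsto(L,gL)$. This gives a properly supported Green datum $\omega_0$ over all of $\CA(\BR)$. By Lemma \ref{localize},
\begin{equation}\label{expand}
 \Int(f)=\sum_a\Int_a(\wt f,\omega_0)+\sum_vJ^{(v)}(\psi_v^0\otimes f),
\end{equation}
and the sum over $a$ is finite.

At each real place, let $\Sigma\subset\CA(\BR)$ be a compact set which contains the positive locus and the image of the support of $\omega_0$. Choose functions $\rho_j$, compactly supported in Cayley charts, whose sum is $1$ on $\Sigma$. Let $(\theta_j,\omega_j)$ be the Gaussian pair in the $j$-th chart, and write $\omega_j=\omega_0+dd^c\beta_j$. Put
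\[
 \Phi_v'=\sum_j\rho_j\theta_j,\qquad \psi_v=\sum_j\rho_j\beta_j .
\]
Then $\Phi'_v$ is a transfer of $1$ on the definite space and of $0$ on the others.

Fix $a\in\CA(F_0)$. Consider the multi-indices $j=(j_v)$ for which $\rho_j(a):=\prod_v\rho_{j_v}(a_v)$ is non-zero. By Lemma \ref{indep}, the complex number
\[
 E_a=\partial J_a(\theta_j\otimes\wt f_0')+\sum_vJ_a^{(v)}(\beta_{j_v}\otimes\wt f)
\]
is independent of $j$. By Theorem \ref{terms} and \eqref{variation}, it is congruent to $-\Int_a(\wt f,\omega_0)$. If all $a_v$ lie in $\Sigma$, then $\sum_j\rho_j(a)=1$. Otherwise $\Int_a(\wt f,\omega_0)=0$, and then $E_a=0$ in $\BC$, by Lemma \ref{indep}. Moreover $J_a^{(v)}$ vanishes unless $a$ is positive at the real places other than $v$. Multiplying by $\rho_j(a)$ and summing over $j$, we obtain in all cases
\begin{equation}\label{final}
 \Int_a(\wt f,\omega_0)\equiv-\partial J_a(\Phi'_\infty\otimes\wt f_0')-\sum_vJ_a^{(v)}(\psi_v\otimes\wt f).
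\end{equation}
By \eqref{alg}, the dependence of $\wt f'_s$ on $s$ contributes only an element of $\BL$. We put $f_{\corr,v}=\psi_v-\psi_v^0$. In view of \eqref{expand} and \eqref{final}, it remains to realize $\Phi'_v$ by a compactly supported function on $G'$.

In a Cayley chart, every orbit closure contains a minimal vector, and minimal vectors with bounded invariants are bounded \cite{RS}. So there is a relatively compact semi-algebraic open set $B\subset S_n(\BR)$ which meets every orbit over a neighborhood of the supports of the $\rho_j$. Integration along a surjective Nash submersion is surjective on Schwartz functions \cite[Th.~B.2.4]{AG}. Hence $\Phi_v'(y)=\int\Psi(h,h^{-1}y)\,dh$ for a Schwartz function $\Psi$ on $\GL_m(\BR)\times B$. By equivariance, we may replace $\Phi_v'$ in $J_a(\cdot,s)$ by the compactly supported function
\[
 \Psi_s=\int\Psi(h,\cdot\,)\,\eta(h)|h|^{-2s}\,dh .
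\]
Let $Z$ be the central element of $\mathfrak{gl}_m(\BR)$ which acts on $J_a(\cdot,s)$ by $s$. To first order in $s$, we may further replace $\Psi_s$ by $\Phi_v''=\Psi_0+Z(\partial_s\Psi_s|_{s=0})$. This function has the same orbital integrals at $s=0$ as $\Phi'_v$.

Finally, put $f_v'(h^{-1},h^{-1}g)=f_1(h)f_2(g)$. Here $f_2$ is compactly supported with twisted push-forward $\Phi''_v$ to $S_n$, and $f_1$ is compactly supported with $\int f_1(h)|h|_F^s\,dh=1+O(s^2)$. Then $f'_\infty=\otimes_vf'_v$ is a Gaussian test function, and $\wt f'_{v,s}=\Phi''_v+O(s^2)$. No choice depended on $f$, on $p$, or on the level.
\end{proof}

\begin{remark}
Suppose that $f$ and $f'$ have regular support. For positive regular semisimple $a$, the spaces $U_a$ are empty, and $\Int_a$ is the contribution of $a$ to the local intersection numbers above $p$. Summing \eqref{final} over these $a$ and using $\log p\notin\BL$, we obtain
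\[
 \sum_{v\mid p}\Int_v(f)=-\sum_{v\mid p}\partial J_v(f'_\infty\otimes f'),
\]
in the notation of \cite{RSZ}. This is the sum over $v\mid p$ of the identities in \cite[Ths.~1.2, 1.3]{RSZ}, for all $n$.
\end{remark}

\end{document}
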